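\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\mdim}{{\rm mdim}}
\newcommand{\rdim}{\underline{\rm rdim}}
\newcommand{\diam}{{\rm diam}}
\newcommand{\rM}{{\rm M}}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\Map}{{\rm Map}}
\newcommand{\pr}{{\rm pr}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\Cb}{{\mathbb C}}
\newcommand{\Fb}{{\mathbb F}}
\newcommand{\Nb}{{\mathbb N}}
\newcommand{\Rb}{{\mathbb R}}
\newcommand{\Tb}{{\mathbb T}}
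\newcommand{\Zb}{{\mathbb Z}}

\begin{document}

\title{The Gap between Topological and Metric Mean Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a free action of $\Zb$ with zero mean dimension whose metric mean dimension is infinite for every compatible metric. This answers a question of Li, and disproves conjectures of Lindenstrauss--Tsukamoto and Gutman--Lindenstrauss--Tsukamoto. The same gap occurs for many other sofic groups, but not for all infinite ones: every action of ${\rm PSL}_n(\overline{\Fb}_p)$ on a compact metrizable space has a metric for which the two mean dimensions agree.
\end{abstract}

\maketitle

\section{Introduction}

Mean dimension, due to Gromov \cite{Gromov}, is a dynamical version of covering dimension. Lindenstrauss and Weiss \cite{LW} defined its metric counterpart, a dynamical version of lower box dimension, and proved that $\mdim(X)\le \mdim_\rM(X,\rho)$ for actions of amenable groups and all compatible metrics $\rho$. Li extended both invariants to sofic groups, together with this comparison theorem \cite[Theorem 6.1]{Li}. Without dynamics, the corresponding inequality is an equality for a suitable metric, by the theorem of Pontrjagin and Schnirelmann \cite{PS}. Li asked whether this remains true for every action of a countably infinite sofic group \cite[Question 6.6]{Li}.

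For $\Zb$, a suitable metric was found by Lindenstrauss for extensions of infinite minimal systems \cite[Theorem 4.3]{Lin}, and by Gutman for systems with the marker property \cite{Gutman}. Under the marker property Lindenstrauss and Tsukamoto obtained the same for upper metric mean dimension, and deduced their double variational principle. They conjectured that the marker property is unnecessary, see \cite[Problems 1.5 and 1.6]{LT}. Recently Gutman, Pessil and Wang \cite{GPW} showed that every action of $\Zb$ has a metric whose metric mean dimension is at most the dynamical dimension of Meyerovitch \cite{Mey}, which settles these problems when that dimension equals the mean dimension. A related conjecture of Gutman, Lindenstrauss and Tsukamoto says that every action of an amenable group with zero mean dimension is an inverse limit of actions with finite entropy \cite[Conjecture 1.1]{GLT}. It is known for actions of $\Zb^k$ with the marker property \cite{Lin,GLT}.

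In this article we show that Li's question has a negative answer and that both conjectures are false. A single free action of $\Zb$, with zero mean dimension and with infinite metric mean dimension for every metric, serves for all three. Moreover, for $\Zb$ the comparison theorem is the only relation between the two invariants. One might then expect counterexamples for every infinite sofic group. We show that this is false too, so that the answer to Li's question depends on the group.

Our lower bounds come from a Borsuk--Ulam theorem applied to periodic points of large prime period. This tool was brought to the study of the marker property by Tsukamoto, Tsutaya and Yoshinaga \cite{TTY} and by Shi \cite{Shi}. For a counterexample to the embedding conjecture of Lindenstrauss and Tsukamoto, see Dranishnikov and Levin \cite{DL}.

The examples are defined in Section~\ref{S-uniform}, where their mean dimension is bounded from above. Section~\ref{S-waist} contains the main tool, an equivariant waist inequality. In Section~\ref{S-sofic} we obtain the infinite gap for sofic approximations with enough symmetry, and hence for all amenable groups with a nontrivial torsion-free abelian normal subgroup. The results for $\Zb$ are Theorems~\ref{T-free} and \ref{T-pairs} in Section~\ref{S-integers}. In Section~\ref{S-simple} we answer Li's question affirmatively for all actions of certain infinite locally finite groups, including ${\rm PSL}_n(\overline{\Fb}_p)$.

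We end the introduction with notation, which follows \cite{Li}. Groups are countable, actions are continuous actions on nonempty compact metrizable spaces unless stated otherwise, logarithms are natural, and $[d]=\{1,\dots,d\}$. For a finite open cover $\cU$, let $\cD(\cU)$ be the least $k$ such that some finite open refinement of $\cU$ covers no point more than $k+1$ times. One has $\cD(\cU\vee\cV)\le\cD(\cU)+\cD(\cV)$. If a continuous map to a compact metrizable space of dimension at most $k$ has each fiber inside a member of $\cU$, then $\cD(\cU)\le k$ \cite[Proposition 2.4 and Corollary 2.5]{LW}.

\begin{definition}
A {\it sofic approximation sequence} for $G$ is a sequence $\Sigma=\{\sigma_i:G\to\Sym(d_i)\}$ with $d_i\to\infty$ such that, for all $s,s'\in G$, the proportion of $a\in[d_i]$ with $\sigma_i(s)\sigma_i(s')a=\sigma_i(ss')a$ tends to $1$, and, if $s\ne s'$, the proportion with $\sigma_i(s)a=\sigma_i(s')a$ tends to $0$.

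Let $G$ act on $X$ and let $\rho$ be a compatible metric. For $\varphi,\psi:[d_i]\to X$, let $\rho_2(\varphi,\psi)$ and $\rho_\infty(\varphi,\psi)$ be the quadratic mean and the maximum of the numbers $\rho(\varphi(a),\psi(a))$. For finite nonempty $F\subseteq G$ and $\delta>0$, let $\Map(\rho,F,\delta,\sigma_i)$ consist of the $\varphi$ with $\rho_2(\varphi\circ\sigma_i(s),s\varphi)\le\delta$ for all $s\in F$. Set
\begin{align*}
\mdim_\Sigma(X)&=\sup_{\cU}\inf_{F,\delta}\varlimsup_{i\to\infty}\frac{\cD(\cU^{d_i}|_{\Map(\rho,F,\delta,\sigma_i)})}{d_i},\\
\mdim_{\Sigma,\rM}(X,\rho)&=\varliminf_{\varepsilon\to0}\inf_{F,\delta}\varlimsup_{i\to\infty}\frac{\log N_\varepsilon(\Map(\rho,F,\delta,\sigma_i),\rho_\infty)}{d_i|\log\varepsilon|},
\end{align*}
where $\cU^{d_i}$ is the product cover and $N_\varepsilon$ is the largest size of an $\varepsilon$-separated subset. Finally $\mdim_{\Sigma,\rM}(X)=\inf_\rho\mdim_{\Sigma,\rM}(X,\rho)$.
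\end{definition}

Suppose that $G$ is amenable, with a left F{\o}lner sequence $\{F_n\}$. Write $\cU^F=\bigvee_{s\in F}s^{-1}\cU$ and $\rho_F(x,y)=\max_{s\in F}\rho(sx,sy)$. Let $S(X,\varepsilon,\rho)$ be the limit of $|F_n|^{-1}\log\min|\cU|$, the minimum being over open covers of $\rho_{F_n}$-mesh less than $\varepsilon$. Then
$$\mdim(X)=\sup_\cU\lim_{n\to\infty}\frac{\cD(\cU^{F_n})}{|F_n|},\qquad \mdim_\rM(X,\rho)=\varliminf_{\varepsilon\to0}\frac{S(X,\varepsilon,\rho)}{|\log\varepsilon|},$$
and $\mdim_\rM(X)=\inf_\rho\mdim_\rM(X,\rho)$. For infinite amenable $G$ and every $\Sigma$ one has \cite[Theorems 3.1 and 5.1]{Li}
\begin{equation}\label{E-amenable}
\mdim_\Sigma(X)=\mdim(X),\qquad \mdim_{\Sigma,\rM}(X,\rho)=\mdim_\rM(X,\rho).
\end{equation}

\section{Actions with Uniformly Convergent Averages}\label{S-uniform}

In this section we give a criterion for the vanishing of mean dimension and define our examples. For a homeomorphism $T$ of $X$ put $A_nf=\frac1n\sum_{b=0}^{n-1}f\circ T^b$. As in \cite{DW}, we call $T$ {\it uniform} if $A_nf$ converges uniformly for every $f\in C(X)$.

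\begin{theorem}\label{T-uniform}
Let a sofic group $G$ act on $X$, and suppose that some $t\in G$ of infinite order acts by a uniform homeomorphism. Then $\mdim_\Sigma(X)\le0$ for every $\Sigma$.
\end{theorem}

For uniquely ergodic actions of $\Zb$ this follows from \cite{SW} and \cite[Theorem 5.4]{LW}: among many disjoint boundaries, one is rarely visited. In our case the rarely visited boundary depends on the orbit, and we pass from one choice to another with the following device.

Let $\lambda=(\lambda_1,\dots,\lambda_M)$ be a probability vector and $r\in\Nb$. Cut $[0,r]$ into consecutive closed intervals $J_1,\dots,J_M$ of lengths $r\lambda_1,\dots,r\lambda_M$, and set
\begin{equation}\label{E-switch}
c_{l,j}(\lambda)=\text{length of }[l-1,l]\cap J_j\qquad(l\in[r],\ j\in[M]).
\end{equation}
These numbers are continuous in $\lambda$, satisfy $\sum_jc_{l,j}=1$, and vanish when $\lambda_j=0$. Call $l$ {\it pure} if $c_{l,j}(\lambda)=1$ for some $j$. All but at most $M-1$ of the $l$ are pure.

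\begin{proof}[Proof of Theorem~\ref{T-uniform}]
Allowing only $F\subseteq\langle t\rangle$ in the definition of $\mdim_\Sigma(X)$ cannot decrease it. So by \eqref{E-amenable} we need only show that a uniform homeomorphism $T$ has zero mean dimension. If closed sets $C_j\subseteq U_j$ cover $X$, then $\bigvee_j\{U_j,X\setminus C_j\}$ refines the open cover $\{U_j\}$. By subadditivity of $\cD$ it is therefore enough to treat a cover $\cU=\{U_0,U_1\}$.

Take a continuous $\phi:X\to[0,1]$ which is $0$ off $U_1$ and $1$ off $U_0$. Fix $M\in\Nb$ and disjoint nondegenerate closed intervals $I_1,\dots,I_M\subseteq(0,1)$. Compose $\phi$ with a continuous monotone function which is $0$ to the left of $I_j$ and $1$ to the right of $I_j$, and call the result $\psi_j$. Choose continuous $f_j:X\to[0,1]$ with disjoint supports such that $f_j=1$ on $\phi^{-1}(I_j)$.

The functions $f_j^*=\lim_nA_nf_j$ are continuous and invariant, and $\sum_jf_j^*\le1$. Hence the open sets $\{f_j^*<2/M\}$ cover $X$. Let $\lambda(x)=(\lambda_j(x))_j$ be a partition of unity subordinate to them, and take $n$ with $\|A_nf_j-f_j^*\|_\infty<1/M$ for all $j$. For $r\in\Nb$ define a continuous map $\Psi:X\to[0,1]^{rn}$ by
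$$\Psi(x)_b=\sum_{j=1}^Mc_{l,j}(\lambda(x))\,\psi_j(T^bx)\qquad\big(l\in[r],\ (l-1)n\le b<ln\big).$$
If $\Psi(x)_b>0$ then $T^bx\in U_1$, and if $\Psi(x)_b<1$ then $T^bx\in U_0$. Thus each fiber of $\Psi$ lies in a member of $\cU^{\{0,\dots,rn-1\}}$.

Suppose that $c_{l,j}(\lambda(x))=1$. Then $f_j^*(x)<2/M$, so $A_nf_j(T^{(l-1)n}x)<3/M$. Consequently at most $3n/M$ coordinates of $\Psi(x)$ in the $l$-th block lie in $(0,1)$. It follows that $\Psi(X)$ lies in a union of faces of the cube of dimension at most $3rn/M+Mn$, and
$$\frac{\cD(\cU^{\{0,\dots,rn-1\}})}{rn}\le\frac3M+\frac Mr.$$
Now let $r\to\infty$ and then $M\to\infty$.
\end{proof}

To force uniform convergence with few equations we remove low frequencies. Band-limited functions were used in mean dimension theory, for a different purpose, by Gutman and Tsukamoto \cite{GT}.

\begin{lemma}\label{L-frequency}
For $0<\beta<1/2$ and $\eta>0$ there is $n\in\Nb$ with the following property. Let $p\in\Nb$, and let $u:\Zb/p\Zb\to[-1,1]$ have mean $\bar u$ and satisfy $\hat u(l)=0$ for all integers $l$ with $0<|l|\le\beta p$. Then $v(a)=\frac1n\sum_{b=0}^{n-1}u(a+b)$ satisfies $|v(a)-\bar u|\le\eta$ for all $a$.
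\end{lemma}
\begin{proof}
The function $\max(0,1-|x|/\beta)$ on $[-1/2,1/2]$ has Fourier coefficients $\kappa(b)=\beta(\frac{\sin\pi\beta b}{\pi\beta b})^2\ge0$, $b\in\Zb$, with sum $1$. Comparing Fourier coefficients gives $\kappa*v=\bar u$. Since $|v(a)-v(a-b)|\le2\min(1,|b|/n)$, we get
$$|v(a)-\bar u|\le2\sum_{b\in\Zb}\kappa(b)\min(1,|b|/n).$$
The right side does not depend on $p$ or $u$, and tends to $0$ as $n\to\infty$.
\end{proof}

\begin{definition}\label{D-example}
Let $t\in G$ have infinite order, let $K$ be a compact metrizable space, and let $0<\theta<1/6$. Let $G$ act on $K^G$ by $(sx)_u=x_{s^{-1}u}$, and form the averages $A_n$ using $t$. Fix continuous functions $f_j:K^G\to[-1,1]$, $j\in\Nb$, each depending on finitely many coordinates, such that every tail of the sequence is dense in $C(K^G,[-1,1])$. Put $\beta_j=2^{-j-1}\theta$, and let $n_j$ be given by Lemma~\ref{L-frequency} for $\beta_j$ and $1/(2j)$. Define $X(K,\theta)$ to be the set of $x\in K^G$ such that
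\begin{equation}\label{E-example}
|A_{n_j}f_j(t^lsx)-A_{n_j}f_j(sx)|\le1/j\qquad\text{for all }j\in\Nb,\ l\in\Zb,\ s\in G.
\end{equation}
\end{definition}

This set is closed and invariant, and contains the constant configurations.

\begin{lemma}\label{L-uniform}
The element $t$ acts on $X(K,\theta)$ by a uniform homeomorphism.
\end{lemma}
\begin{proof}
In the supremum norm over $X(K,\theta)$ one has $\|A_nf_j-A_nA_{n_j}f_j\|\le2n_j/n$, and $\|A_nA_{n_j}f_j-A_{n_j}f_j\|\le1/j$ by \eqref{E-example}. So for continuous $f:X(K,\theta)\to[-1,1]$,
$$\varlimsup_{n,n'\to\infty}\|A_nf-A_{n'}f\|\le2\|f-f_j\|+2/j.$$
By Tietze's theorem the right side has infimum $0$ over $j$.
\end{proof}

\section{An Equivariant Waist Inequality}\label{S-waist}

In this section we show that a small number of equivariant equations cannot cut a cube down to a metrically small set, even after an equivariant perturbation of the coordinates.

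Let $P$ be a nontrivial elementary abelian $p$-group. Denote by $E_m$ the join of $m+1$ copies of $P$. Its points are formal convex combinations $e=\sum_{j=1}^{m+1}\lambda_j\gamma_j$ with $\gamma_j\in P$. It is an $(m-1)$-connected finite complex of dimension $m$ on which $P$ acts freely. For a finite set $I$ we give $\Rb^I$ the normalized norm $\|x\|_2=(|I|^{-1}\sum_{a\in I}x_a^2)^{1/2}$.

\begin{theorem}\label{T-waist}
Let $0<\theta<1/6$, $C=256/\sqrt\theta$, and $p\ge1+3/\theta$. Let $P$ act freely on a set $I$ with $N$ elements, and let $1\le m\le\theta N$. Let $W$ be a real representation of $P$ with $\dim W\le m$ and no nonzero fixed vector. Put $B=[-1,1]^I$, and let
$$\Phi:E_m\times B\to\Rb^I,\qquad\Theta:E_m\times B\to W$$
be continuous equivariant maps with $\|\Phi(e,x)-x\|_\infty\le1/4$ everywhere. Then there is a $P$-invariant Borel probability measure $\nu$ on $\Theta^{-1}(0)$ such that
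$$\nu\{\|\Phi-z\|_2\le\varepsilon\}\le(C\varepsilon^{1-6\theta})^N\qquad\text{for all }z\in\Rb^I,\ 0<\varepsilon<1.$$
\end{theorem}

Gromov's waist inequality \cite{Waist}, and the waist inequalities applied to mean dimension by Huo, Ouyang, Shi and Tsukamoto \cite{HOST}, provide some large fiber of a map. We need the particular fiber over $0$ to be large, with $C$ independent of $p$. In the next two lemmas the hypotheses of Theorem~\ref{T-waist} are in force. The first is a Borsuk--Ulam theorem, proved by the usual Euler class argument.

\begin{lemma}\label{L-BU}
For every continuous equivariant map $y:E_m\to[-1/2,1/2]^I$ there is $(e,x)\in E_m\times B$ with $\Phi(e,x)=y(e)$ and $\Theta(e,x)=0$.
\end{lemma}
\begin{proof}
We use cohomology with coefficients in $\Fb_p$. Let $\cV$ and $\cW$ be the vector bundles over $E_m/P$ associated with $\Rb^I$ and $W$. They are orientable since $|P|$ is odd.

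The representation $W$ is a sum of nontrivial complex characters, viewed as real planes. So its Euler class in $H^*(BP)$ is a product of nonzero linear forms in the polynomial subalgebra generated by the first Chern classes of characters. In particular it is nonzero. As $E_m$ is $(m-1)$-connected, $E_m/P$ is the $m$-skeleton of a model of $BP$, and $H^*(BP)\to H^*(E_m/P)$ is injective in degrees at most $m$. Thus the Euler class of $\cW$ is nonzero.

Since $\|\Phi(e,x)-y(e)-x\|_\infty\le3/4$, the formula $(e,x)\mapsto(e,\Phi(e,x)-y(e),\Theta(e,x))$ defines a map of pairs
$$\big((E_m\times B)/P,\ (E_m\times\partial B)/P\big)\longrightarrow\big(\cV\oplus\cW,\ (\cV\oplus\cW)\setminus\text{zero section}\big),$$
and the linear homotopy to $(e,x)\mapsto(e,x,0)$ is a homotopy of maps of pairs. The latter map pulls the Thom class of $\cV\oplus\cW$ back to the product of the Thom class of $\cV$ and the Euler class of $\cW$. This is nonzero by the Thom isomorphism. Hence the image of the former map meets the zero section.
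\end{proof}

We apply Lemma~\ref{L-BU} to a random map $y$, which plays the part of the random point in the proof of \cite[Theorem 4.2]{LW}. A union bound over the $|P|^{m+1}$ top simplices of $E_m$ would make $C$ depend on $p$. We avoid this by applying \eqref{E-switch} to Fourier coefficients.

\begin{lemma}\label{L-random}
There are a closed Euclidean ball $\Omega$ and a continuous map $(\omega,e)\mapsto y_\omega(e)$ from $\Omega\times E_m$ to $[-1/2,1/2]^I$ such that each $y_\omega$ is equivariant and the following holds. For all $z\in\Rb^I$ and $0<\varepsilon<1$, the set of $\omega$ satisfying $\min_e\|y_\omega(e)-z\|_2\le\varepsilon$ has normalized Lebesgue measure at most $(C\varepsilon^{1-6\theta})^N$.
\end{lemma}
\begin{proof}
Let $V\subseteq\Rb^I$ be the orthogonal complement of the fixed vectors. Fourier expansion on each orbit identifies $(V,\|\cdot\|_2)$ isometrically with $\Cb^r$, where $2r\ge N-N/p$, so that $P$ acts on the $l$-th coordinate by a character $\chi_l$. Each orbit contributes one character from each conjugate pair of nontrivial characters. The nontrivial characters split into sets $\{\chi,\chi^2,\dots,\chi^{p-1}\}$, and from each set we choose $\chi,\chi^2,\dots,\chi^{(p-1)/2}$, in this order. Then the list $\chi_1,\dots,\chi_r$ is a concatenation of $q\le N/(p-1)$ geometric progressions.

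For $e=\sum_j\lambda_j\gamma_j$ define $u(e)\in\Cb^r$ by
$$u_l(e)=\sum_{j=1}^{m+1}c_{l,j}(\lambda)\chi_l(\gamma_j).$$
This is well defined and continuous on the join, $|u_l|\le1$, and $u_l(\gamma e)=\chi_l(\gamma)u_l(e)$. Let $\Omega$ be the ball of radius $\eta=\sqrt\theta/2$ about $0$ in $V$. Regard the coordinatewise product $\omega u(e)\in\Cb^r$ as a vector of $\Rb^I$, and let $y_\omega(e)$ be its coordinatewise truncation to $[-1/2,1/2]^I$. Then $y_\omega$ is equivariant. Since $\|\omega u(e)\|_2\le\eta$, truncation alters at most $4\eta^2N=\theta N$ coordinates.

Fix $z$ and $\varepsilon$. Let $\cN\subseteq\Cb^r$ consist of the vectors obtained as follows: cut $[r]$ into at most $m+q$ intervals, and on each interval, of length $n$ say, place a progression $(\alpha,\alpha\zeta,\dots,\alpha\zeta^{n-1})$, where $\alpha$ is a $\lceil2\pi/\varepsilon\rceil$-th root of unity and $\zeta$ is a $\lceil2\pi n/\varepsilon\rceil$-th root of unity. There are at most $2^r$ ways to cut, and the product of the lengths is at most $2^r$. Therefore
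$$|\cN|\le4^r(8/\varepsilon)^{2(m+q)}.$$
Given $e$, let $j(l)$ be the least $j$ with $l\in J_j$, in the notation of \eqref{E-switch}. It is nondecreasing in $l$, so $(\chi_l(\gamma_{j(l)}))_l$ is a concatenation of at most $m+q$ geometric progressions in the unit circle. This vector agrees with $u(e)$ at every pure $l$. Rounding the first term and the ratio of each progression, we find $v\in\cN$ with $|u_l(e)-v_l|\le\varepsilon$ for all pure $l$.

Suppose now that $\|y_\omega(e)-z\|_2\le\varepsilon$. Let $S\subseteq[r]$ be the set of indices which are not pure and $S'\subseteq I$ the set of altered coordinates, so that $|S|\le m$ and $|S'|\le\theta N$. Then $\omega v$ is within $(1+\eta)\varepsilon\le2\varepsilon$ of $z+\Cb^S+\Rb^{S'}$. Hence it is within $2\varepsilon$ of the orthogonal projection of this affine space to $V$, which has codimension $c\ge2r-2m-\theta N$ in $V$.

For fixed $v$, the vector $\omega v$ is uniformly distributed in $\Omega$. The part of $\Omega$ within $2\varepsilon$ of an affine subspace of codimension $c$ lies in the product of a $(2r-c)$-ball of radius $\eta$ and a $c$-ball of radius $2\varepsilon$. A product of two unit balls lies in a ball of radius $\sqrt2$, so this part has normalized measure at most $2^r(2\varepsilon/\eta)^c$. Summing over $v$, $S$ and $S'$, we bound the measure in question by
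$$4^r(8/\varepsilon)^{2(m+q)}\cdot2^r\cdot2^N\cdot2^r(2/\eta)^N\varepsilon^{2r-2m-\theta N}\le(128/\eta)^N\varepsilon^{2r-4m-2q-\theta N},$$
where we used $2r\le N$ and $2(m+q)\le N$. Finally $128/\eta=C$, and the last exponent is at least $(1-5\theta-\frac3{p-1})N\ge(1-6\theta)N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T-waist}]
The set of $(\omega,e,x)$ with $\Phi(e,x)=y_\omega(e)$ and $\Theta(e,x)=0$ is compact, and by Lemma~\ref{L-BU} it projects onto $\Omega$. So it carries a Borel probability measure projecting to the normalized Lebesgue measure. The image of this measure in $E_m\times B$ satisfies the required bound by Lemma~\ref{L-random}. Since $\Phi$ is equivariant, the bound survives averaging over $P$.
\end{proof}

\section{Separation of Sofic Mean Dimensions}\label{S-sofic}

In this section we bound the sofic metric mean dimension of $X(K,\theta)$ from below. We keep $G$, $t$ and $\theta$ as in Definition~\ref{D-example}, and $C$ as in Theorem~\ref{T-waist}.

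\begin{definition}
A sofic approximation sequence $\Sigma$ is {\it $t$-symmetric} if $\sigma_i(e_G)$ is the identity for all $i$, and there are primes $p_i\to\infty$ and nontrivial elementary abelian $p_i$-groups $P_i$ acting freely on $[d_i]$, such that $P_i$ commutes with $\sigma_i(G)$ and $\sigma_i(t)$ preserves every $P_i$-orbit.
\end{definition}

The basic example is $\Zb$ acting on $\Zb/p_i\Zb$ by translation, with $t=1$. Taking its product with a sofic approximation sequence of any sofic group $H$, normalized at the identity, gives a $t$-symmetric sequence for $H\times\Zb$.

\begin{theorem}\label{T-gap}
Let $\Sigma$ be $t$-symmetric, let $K=[-1,1]^k\times K'$ with $k\in\Nb$ and $K'$ nonempty, compact and metrizable, and let $X=X(K,\theta)$. Then
$$\mdim_\Sigma(X)=0\qquad\text{and}\qquad\mdim_{\Sigma,\rM}(X)\ge(1-6\theta)k.$$
In particular, $\mdim_{\Sigma,\rM}(X)=+\infty$ when $K$ is the Hilbert cube.
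\end{theorem}

Let $\pr:K^G\to[-1,1]^k$ send $x$ to the first component of $x_{e_G}$. As in \cite[Section 7]{Li}, to $\xi\in K^{[d_i]}$ we attach the map $\varphi_\xi:[d_i]\to K^G$ given by $\varphi_\xi(a)_s=\xi(\sigma_i(s^{-1})a)$. Call $\xi$ {\it balanced} if for every $j$ the function
$$a\mapsto\frac1{n_j}\sum_{b=0}^{n_j-1}f_j\big(\varphi_\xi(\sigma_i(t)^ba)\big)$$
varies by at most $1/j$ along each cycle of $\sigma_i(t)$. Put $m_i=\lfloor\theta d_i\rfloor$, and form $E_{m_i}$ from the group $P_i$.

\begin{lemma}\label{L-balanced}
Let $g:K^G\to\Rb^k$ be continuous with $\|g-\pr\|_\infty\le1/4$. Suppose that $p_i\ge1+3/\theta$, and let $w:E_{m_i}\to(K')^{[d_i]}$ be continuous and equivariant. Then there is a $P_i$-invariant Borel probability measure $\nu_i$ on the set of balanced $\xi$ with second component in $w(E_{m_i})$ such that
$$\nu_i\{\xi:\|g\circ\varphi_\xi-z\|_2\le\varepsilon\}\le(C\varepsilon^{1-6\theta})^{kd_i}$$
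for all $z\in\Rb^{[d_i]\times[k]}$ and $0<\varepsilon<1$.
\end{lemma}
\begin{proof}
We drop the index $i$. On each $P$-orbit, $\sigma(t)$ commutes with the regular action of the abelian group $P$, and so agrees with an element of $P$. Thus its cycles have length $1$ or $p$, and each of its eigenvalues other than $1$ on $\Cb^{[d]}$ has multiplicity at most $d/p$.

Let $W_j\subseteq\Rb^{[d]}$ be the space of real vectors in the sum of the eigenspaces for the eigenvalues $\exp(2\pi\sqrt{-1}\,l/p)$ with $0<|l|\le\beta_jp$. It is $P$-invariant and $\dim W_j\le2\beta_jd$. It has no nonzero $P$-fixed vector, because such vectors are fixed by $\sigma(t)$. The sum $W=\bigoplus_jW_j$ has dimension at most $\theta d$, hence at most $m$.

Take $I=[d]\times[k]$. For $e\in E_m$ and $x\in[-1,1]^I$ put $\xi=(x,w(e))$. Let $\Phi(e,x)=g\circ\varphi_\xi$, and let the $j$-th component of $\Theta(e,x)$ be the orthogonal projection of $f_j\circ\varphi_\xi$ to $W_j$. These maps are equivariant since $P$ commutes with $\sigma(G)$, and $\|\Phi(e,x)-x\|_\infty\le1/4$ since $\pr\circ\varphi_\xi=x$. If $\Theta(e,x)=0$, then Lemma~\ref{L-frequency} applies to each $f_j\circ\varphi_\xi$ on each cycle of length $p$, so $\xi$ is balanced. Now push the measure of Theorem~\ref{T-waist} forward by $(e,x)\mapsto\xi$.
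\end{proof}

\begin{proof}[Proof of Theorem~\ref{T-gap}]
As $X$ has a fixed point, $\mdim_\Sigma(X)\ge0$. Equality follows from Theorem~\ref{T-uniform} and Lemma~\ref{L-uniform}.

Let $\rho$ be a compatible metric on $X$. By a theorem of Hausdorff \cite{Hausdorff}, a compatible metric on a closed subset of a metrizable space extends to a compatible metric on the whole space. We extend $\rho$ to $K^G$, while $\Map$ still refers to maps into $X$. Lipschitz functions are dense in $C(K^G)$, so there is an $L$-Lipschitz map $g:(K^G,\rho)\to(\Rb^k,\|\cdot\|_\infty)$, for some $L\ge1$, with $\|g-\pr\|_\infty\le1/4$. Let $\nu_i$ be given by Lemma~\ref{L-balanced} with $w$ constant.

Fix $s\in G$, $b\in\Zb$ and a finite set of coordinates. For all $a\in[d_i]$ outside a set of size $o(d_i)$ which does not depend on $\xi$, the points $\varphi_\xi(\sigma_i(t)^b\sigma_i(s)a)$ and $t^bs\varphi_\xi(a)$ agree at these coordinates. This has two consequences as $i\to\infty$, both uniform over balanced $\xi$. First, $\rho_2(\varphi_\xi\circ\sigma_i(s),s\varphi_\xi)\to0$ for each $s$. Second, any given finite set of the inequalities \eqref{E-example} holds at $x=\varphi_\xi(a)$ for all but $o(d_i)$ of the $a$.

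Let $\psi_\xi(a)$ be a point of $X$ nearest to $\varphi_\xi(a)$. By compactness, every neighborhood of $X$ contains the set defined by some finite set of the inequalities \eqref{E-example}. Hence $\rho_2(\psi_\xi,\varphi_\xi)\to0$ uniformly over balanced $\xi$. Fix $F$, $\delta$ and $0<\varepsilon<1/(2L)$. Since each $s\in F$ acts uniformly continuously, for large $i$ and all balanced $\xi$ we have
$$\psi_\xi\in\Map(\rho,F,\delta,\sigma_i),\qquad\rho_2(\psi_\xi,\varphi_\xi)\le\varepsilon.$$

Let $\cE$ be a maximal $(\rho_\infty,\varepsilon)$-separated subset of $\Map(\rho,F,\delta,\sigma_i)$. Every balanced $\xi$ then satisfies $\|g\circ\varphi_\xi-g\circ\psi\|_2\le2L\varepsilon$ for some $\psi\in\cE$. By Lemma~\ref{L-balanced} we get $1\le|\cE|(C(2L\varepsilon)^{1-6\theta})^{kd_i}$, that is,
$$\frac{\log|\cE|}{d_i}\ge(1-6\theta)k|\log(2L\varepsilon)|-k\log C.$$
This gives $\mdim_{\Sigma,\rM}(X,\rho)\ge(1-6\theta)k$.
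\end{proof}

The next corollary covers, for instance, all infinite virtually polycyclic groups and all nontrivial torsion-free solvable groups.

\begin{corollary}\label{C-amenable}
Let $G$ be an amenable group with a nontrivial torsion-free abelian normal subgroup. Then $G$ has an action with $\mdim_\Sigma(X)=0$ and $\mdim_{\Sigma,\rM}(X)=+\infty$ for every $\Sigma$.
\end{corollary}
\begin{proof}
Let $t\ne e_G$ lie in the normal subgroup. By \eqref{E-amenable} and Theorem~\ref{T-gap} it is enough to find one $t$-symmetric sequence. Given a finite $F\subseteq G$ and $\delta>0$, take a finite $F'$ with $\sum_{s\in F}|sF'\triangle F'|<\delta|F'|$. The group $A$ generated by $\{u^{-1}tu:u\in F'\}$ is free abelian of finite positive rank. The push-forward $h$ of $1_{F'}$ to $G/A$ satisfies $\sum_{s\in F}\|sh-h\|_1<\delta\|h\|_1$. So one of the sets $\Lambda=\{h\ge n\}$, $n\in\Nb$, satisfies $\sum_{s\in F}|s\Lambda\triangle\Lambda|<\delta|\Lambda|$.

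For a prime $p$ let $A^p$ be the subgroup of $p$-th powers. Take $p>1/\delta$ so large that $u^{-1}s^{-1}s'u\notin A^p$ for all $u\in F'$ and distinct $s,s'\in F$. Let $D$ be the preimage of $\Lambda$ in $G/A^p$. The group $P=A/A^p$ acts freely on $D$ from the right, and its orbits are the fibers over $\Lambda$. For each $s\in G$, left multiplication $D\cap s^{-1}D\to sD\cap D$ is a $P$-equivariant bijection. Extend it to a $P$-equivariant permutation $\sigma(s)$ of $D$.

For $s\in F$, this permutation is left multiplication outside a set of at most $\delta|D|$ points. Each point of $D$ has the form $uaA^p$ with $u\in F'$ and $a\in A$. Hence $t$ preserves every $P$-orbit in $D$, and the left multiplications by distinct elements of $F$ differ at every point of $D$. Letting $F$ increase to $G$ and $\delta\to0$, we obtain a $t$-symmetric sequence.
\end{proof}

\section{Actions of the Integers}\label{S-integers}

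In this section we take $G=\Zb$ and $t=1$. We remove the periodic points from the example, and determine all possible values of the two mean dimensions.

Let $\mu$ be an invariant Borel probability measure for a homeomorphism $T$ of $(X,\rho)$. The rate distortion function $R(\rho,\mu,\varepsilon)$ is the infimum of $I(x;y)/n$, where $I$ denotes mutual information, over all $n\in\Nb$ and all random variables $x\in X$ and $y=(y_0,\dots,y_{n-1})\in X^n$ such that $x$ has law $\mu$ and $\frac1n\sum_{a=0}^{n-1}{\mathbb E}\rho(T^ax,y_a)<\varepsilon$. The {\it lower rate distortion dimension} is
$$\rdim(X,\rho,\mu)=\varliminf_{\varepsilon\to0}\frac{R(\rho,\mu,\varepsilon)}{|\log\varepsilon|}.$$
It never exceeds $\mdim_\rM(X,\rho)$ \cite[Section 3]{LT}. The double variational principle asserts that $\mdim(X)=\min_\rho\sup_\mu\rdim(X,\rho,\mu)$, and it holds under the marker property \cite[Theorem 1.1]{LT}.

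\begin{theorem}\label{T-free}
There is a homeomorphism $T$ of a compact metrizable space $X$, without periodic points, such that:
\begin{enumerate}
\item $\mdim(X)=0$;
\item $\mdim_\rM(X,\rho)=\sup_\mu\rdim(X,\rho,\mu)=+\infty$ for every compatible metric $\rho$;
\item $(X,T)$ is not an inverse limit of systems with finite topological entropy.
\end{enumerate}
\end{theorem}

Write $\Tb=\Rb/\Zb$, and for $n\in\Nb$ set
$$Y_n=\{w\in\Tb^\Zb:\text{ for each }a,\ w_{a+n}-w_a=\tfrac12\text{ or }w_{a+2n}-w_{a+n}=\tfrac12\}.$$
This set is closed, is invariant under the shift and the reflection of $\Zb$, and contains no $n$-periodic sequence. Shifts of this kind occur in the work of Shi and Tsukamoto on the coindex of periodic points \cite{Shi,ST}.

\begin{lemma}\label{L-aperiodic}
Let $p\ge11$ be prime, $P=\Zb/p\Zb$, $m\le p/6$ and $1\le n<p$. Then there is a continuous equivariant map from $E_m$ to $\Tb^{P}$ whose values, viewed as $p$-periodic sequences, lie in $Y_n$.
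\end{lemma}
\begin{proof}
Let $\Lambda$ be the space of probability vectors $\lambda$ on $P$ with $\lambda(a)\lambda(a+n)=0$ for all $a$. This is the independence complex of a cycle of length $p$. By Kozlov's computation \cite{Kozlov} it is homotopy equivalent to the sphere $S^{l-1}$, where $p=3l\pm1$. As $l-1\ge(p-4)/3\ge m$, the free $m$-dimensional complex $E_m$ can be mapped equivariantly to $\Lambda$, one orbit of cells at a time.

For $c\in P$ define $\langle c\rangle\in\{0,\dots,p-1\}$ by $\langle c\rangle n=c$ in $P$. The formula
$$w(\lambda)_a=\frac12\sum_{b\in P}\lambda(b)\langle a-b\rangle\pmod 1$$
defines a continuous equivariant map $\Lambda\to\Tb^P$, and $w(\lambda)_{a+n}-w(\lambda)_a=\frac12-\frac p2\lambda(a+n)$. Since $\lambda(a+n)\lambda(a+2n)=0$, we have $w(\lambda)\in Y_n$.
\end{proof}

Take $K=[-1,1]^\Nb\times\Tb^\Nb$ and $\theta=1/12$, and let $T$ be the shift. Let $X$ consist of the points of $X(K,\theta)$ whose $n$-th circle component lies in $Y_n$ for every $n$. For $k\in\Nb$ we split off the first $k$ interval coordinates of $K$, which defines $\pr$ as in Section~\ref{S-sofic}. The next lemma shows in particular that $X$ is nonempty.

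\begin{lemma}\label{L-entropy}
Let $g:X\to\Rb^k$ be continuous with $\|g-\pr\|_\infty\le1/4$. Then there is an invariant Borel probability measure $\mu$ on $X$ with the following property. For each $0<\varepsilon<1$, some translate of the partition of $\Rb^k$ into grid cubes of side $\varepsilon$ pulls back under $g$ to a partition $\alpha$ satisfying
\begin{equation}\label{E-entropy}
\frac1nH_\mu\Big(\bigvee_{a=0}^{n-1}T^{-a}\alpha\Big)\ge\frac k2|\log\varepsilon|-k\log C\qquad\text{for all }n\in\Nb.
\end{equation}
\end{lemma}
\begin{proof}
Extend $g$ continuously to $K^\Zb$, keeping $\|g-\pr\|_\infty\le1/4$. Let $\Zb$ act on $\Zb/p\Zb$ by translation, for a large prime $p$. Then $\varphi_\xi(a)=T^a\varphi_\xi(0)$, and $\xi$ is balanced exactly when $\varphi_\xi(0)\in X(K,\theta)$. Apply Lemma~\ref{L-balanced} to the map $w$ whose $n$-th circle component is given by Lemma~\ref{L-aperiodic} for $n<p$, and whose other components are $0$. The law $\mu_p$ of $\varphi_\xi(0)$ is a $T$-invariant measure on $X(K,\theta)$, under which the $n$-th circle component lies in $Y_n$ for $n<p$. Thus a subsequence of $\{\mu_p\}$ converges weakly to an invariant measure $\mu$ on $X$.

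Given $\varepsilon$, translate the grid so that the boundaries of its cubes are $g_*\mu$-null. Each atom of $\bigvee_{a=0}^{p-1}T^{-a}\alpha$ has $\mu_p$-measure at most $(C\varepsilon^{1/2})^{kp}$. So \eqref{E-entropy} holds for $\mu_p$ and $n=p$. For an invariant measure the left side of \eqref{E-entropy} is nonincreasing in $n$, so it holds for $\mu_p$ and all $n\le p$. Now fix $n$ and pass to the limit, using that the atoms have $\mu$-null boundaries.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T-free}]
The conditions defining the $Y_n$ exclude periodic points. As a subsystem of $X(K,\theta)$, the system $X$ is uniform, and (1) follows from Theorem~\ref{T-uniform}.

For (2), fix $\rho$ and $k$, and apply Lemma~\ref{L-entropy} to an $L$-Lipschitz map $g:(X,\rho)\to(\Rb^k,\|\cdot\|_\infty)$. Given $\varepsilon$, let $Q(x)\in\Zb^k$ be the index of the grid cube containing $g(x)$. Let $x,y$ be as in the definition of $R(\rho,\mu,\varepsilon)$, and put $D_a=Q(T^ax)-Q(y_a)$. Then $\|D_a\|_1\le k(1+L\rho(T^ax,y_a)/\varepsilon)$. Since $\sum_{v\in\Zb^k}\exp(-\|v\|_1)\le3^k$, Gibbs' inequality gives $H(D_a)\le{\mathbb E}\|D_a\|_1+k\log3$. By the data processing inequality and \eqref{E-entropy},
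\begin{align*}
\frac{I(x;y)}n&\ge\frac1nH\big((Q(T^ax))_{a=0}^{n-1}\big)-\frac1n\sum_{a=0}^{n-1}H(D_a)\\
&\ge\frac k2|\log\varepsilon|-k(\log C+1+L+\log3).
\end{align*}
Thus $\rdim(X,\rho,\mu)\ge k/2$, and $k$ was arbitrary.

Suppose that (3) fails. Then the continuous maps $X\to\Rb$ which pass through a factor of finite entropy are dense in $C(X)$. Apply Lemma~\ref{L-entropy} with $k=1$ to such a map $g$. The entropy $h_\mu(T,\alpha)$ is at most the topological entropy of the factor, for every $\varepsilon$. This contradicts \eqref{E-entropy} as $\varepsilon\to0$.
\end{proof}

\begin{theorem}\label{T-pairs}
For any $0\le a\le b\le+\infty$ there is an action of $\Zb$ with $\mdim(X)=a$ and $\mdim_\rM(X)=b$.
\end{theorem}
\begin{proof}
If $b=0$ take a point. Assume $b>0$. For a system $(Y,T)$, let $Y^{(n)}$ be the tower $Y\times[n]$, in which $(y,j)\mapsto(y,j+1)$ for $j<n$ and $(y,n)\mapsto(Ty,1)$. Since $n$ steps in the tower make one step in $Y$, we have $\mdim(Y^{(n)})=\mdim(Y)/n$ and $\mdim_\rM(Y^{(n)})\ge\mdim_\rM(Y)/n$. If $Y$ is a subshift of $([-1,1]^k)^\Zb$, use the metric $\sum_{l\in\Zb}2^{-|l|}\|x_l-y_l\|_\infty$ on each level and put different levels at distance $6$. Counting grid cubes shows that this metric $\rho$ satisfies $\varlimsup_{\varepsilon\to0}S(Y^{(n)},\varepsilon,\rho)/|\log\varepsilon|\le k/n$. The full shift $([-1,1]^k)^\Zb$ has mean dimension $k$ \cite[Proposition 3.3]{LW}.

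Choose a sequence of towers $X([-1,1]^k,\theta)^{(n)}$ with $k/n<b$ and $(1-6\theta)k/n\to b$. If $a>0$, choose also a sequence of towers over full shifts with $k/n<a$ and $k/n\to a$. List all these systems as $X_1,X_2,\dots$, and let $X$ be the one-point compactification of their disjoint union. Every neighborhood of $\infty$ contains an invariant clopen set whose complement is a finite union of the $X_j$. Hence $\mdim(X)=\sup_j\mdim(X_j)=a$. Also $\mdim_\rM(X)\ge\sup_j\mdim_\rM(X_j)\ge b$ by Theorem~\ref{T-gap}.

Suppose that $b<+\infty$. The metric $\rho_j$ on $X_j$ described above satisfies $S(X_j,\varepsilon,\rho_j)\le b\log(1/\varepsilon)+c_j$ for $\varepsilon\le6$, with some constant $c_j$, and $S(X_j,\varepsilon,\rho_j)=0$ for $\varepsilon>6$. After multiplying $\rho_j$ by a small constant, we may thus assume that $\diam(X_j,\rho_j)<2^{-j}$ and $S(X_j,\varepsilon,\rho_j)\le b|\log\varepsilon|$ for all $0<\varepsilon<1$. Extend these metrics to a compatible metric $\rho$ on $X$ by putting the points of $X_j$ at distance $2^{-j}$ from $\infty$, and at distance $2^{-j}+2^{-j'}$ from the points of $X_{j'}$ for $j'\ne j$. For each $0<\varepsilon<1$, the space $X$ is the union of finitely many $X_j$ and an invariant clopen set of diameter less than $\varepsilon$. So $S(X,\varepsilon,\rho)\le b|\log\varepsilon|$, and $\mdim_\rM(X)\le b$.
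\end{proof}

\section{Locally Finite Simple Groups}\label{S-simple}

In this section we find infinite groups for which the gap never occurs. For a nontrivial finite group $H$, let $\tau(H)$ be the maximum of $|\chi(h)|/\chi(e_H)$ over all nontrivial irreducible complex characters $\chi$ and all $h\ne e_H$.

\begin{theorem}\label{T-simple}
Let an infinite group $G$ be the union of an increasing sequence of finite subgroups $H_i$ with $\tau(H_i)\log|H_i|\to0$. Then for every action of $G$ on a compact metrizable space $X$ there is a compatible metric $\rho$ with
$$\mdim_{\Sigma,\rM}(X,\rho)=\mdim_\Sigma(X)\qquad\text{for every }\Sigma.$$
This applies to $G={\rm PSL}_n(\Fb)$, for $n\ge2$ and any infinite algebraic extension $\Fb$ of a finite field.
\end{theorem}

The last assertion follows from Gluck's theorem that $\tau(H)\le c/\sqrt q$, with an absolute constant $c$, for finite simple groups of Lie type over $\Fb_q$ \cite{Gluck93,Gluck95}. For $n=2$ this bound can be read from the classical character tables.

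Once one has a substitute for markers, the proof follows the Baire category scheme of Lindenstrauss \cite{Lin}. The substitute comes from the failure of Borsuk--Ulam theorems for perfect groups. Actions as in the next lemma, and the method of constructing them, are due to Oliver \cite{Oliver75,Oliver76}. We give a proof because we need the bound on the dimension. The complexes need not be finite.

\begin{lemma}\label{L-Oliver}
Let $H$ be a nontrivial finite perfect group. There is an $H$-CW complex $Y$ of dimension at most $\log_2|H|+3$ such that $Y^H$ is empty and the fixed set $Y^J$ is contractible for every proper subgroup $J$.
\end{lemma}
\begin{proof}
Put $n_J=2+\lfloor\log_2[H:J]\rfloor$. Starting from the empty complex, we treat the conjugacy classes of proper subgroups in order of nonincreasing size. At the step for $J$ we make $Y^J$ contractible by attaching orbits of cells of type $H/J$ and dimension at most $n_J+1$. This does not change the fixed sets treated earlier.

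Consider the complex $Y$ just before this step. Write $A=Y^J$, $\Gamma=N_H(J)/J$ and $n=n_J$. The stabilizer of each cell of $A$ strictly contains $J$, so $\dim A\le n$. If $R=J'/J$ is a nontrivial subgroup of $\Gamma$ of prime power order, then $J'\ne H$ because $H$ is perfect, and so $A^R=Y^{J'}$ is contractible. Attach free $\Gamma$-orbits of cells of dimension at most $n$ to $A$ to obtain an $(n-1)$-connected complex $A'$.

We claim that $M=H_n(A';\Zb)$ is a projective $\Zb\Gamma$-module. As a subgroup of a chain group it is free abelian. Let $S$ be a nontrivial Sylow subgroup of $\Gamma$. The points of $A'$ with nontrivial stabilizer in $S$ form the subcomplex $A_S=\bigcup_{1\ne R\le S}A^R$. All intersections of the sets in this finite union are contractible, so $A_S$ is acyclic. Therefore
$$0\to M\to C_n(A',A_S)\to\dots\to C_0(A',A_S)\to0$$
is exact. The chain groups here are free $\Zb S$-modules, so the sequence splits and $M$ is projective over $\Zb S$. By transfer, ${\rm Ext}^1_{\Zb\Gamma}(M,\cdot)$ is annihilated by the index of every Sylow subgroup. It therefore vanishes, as claimed.

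By the Eilenberg swindle, $M\oplus M'$ is free for some free $\Zb\Gamma$-module $M'$. Attach free orbits of $n$-cells to $A'$, each cell by a constant map, so that the $n$-th homology becomes $M\oplus M'$. By the Hurewicz theorem we may then attach free orbits of $(n+1)$-cells along a basis of this module. The resulting complex $A''$ is simply connected and acyclic, hence contractible. Since $(H/J)^J=\Gamma$, each free $\Gamma$-orbit of cells added to $A$ determines an $H$-orbit of cells of type $H/J$ to be added to $Y$. After adding them, the $J$-fixed set is $A''$.
\end{proof}

\begin{lemma}\label{L-selector}
Let $H$ be a finite group with $\tau=\tau(H)<1$, and let $H_0$ be a subgroup. Let $H$ act on a compact metrizable space $X'$, and suppose that some continuous $f:X'\to\Rb^n$ is nonconstant on every orbit. Then there is a continuous $\lambda:X'\to[0,1]$ with the following property. For each $x\in X'$, the function $s\mapsto\lambda(sx)$ is a probability vector on every right coset of $H_0$, and the proportion of cosets on which it is not a point mass is at most
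$$\eta=3\tau|H_0|(\log_2|H|+4).$$
\end{lemma}
\begin{proof}
Let $\Delta$ be the convex set of $z\in[0,1]^H$ which restrict to a probability vector on each coset $H_0s$. Let $H$ act on it by $(\gamma z)(s)=z(s\gamma)$. Define the {\it defect} of $z$ as the proportion of cosets on which $z$ is not a point mass. It is constant on orbits.

Let $J$ be a proper subgroup, of index $d$. The permutation character of $H/J$ is $1+\psi$, where $\psi$ has no trivial constituent. Thus $|\psi(h)|\le\tau(d-1)$ for $h\ne e_H$. Some $h$ has no fixed point in $H/J$, which gives $1\le\tau(d-1)$. Hence $1/d\le\tau$, and each $h\ne e_H$ fixes at most $2\tau d$ points of $H/J$.

Let $J$ act on the right cosets of $H_0$ by right multiplication. Each orbit contains at most a proportion $|H_0|/d\le\tau|H_0|$ of the cosets. A coset $H_0s$ has nontrivial stabilizer only if some $h\in H_0\setminus\{e_H\}$ fixes $sJ$, and this happens for at most a proportion $2\tau|H_0|$ of the cosets. Choose point masses equivariantly on the cosets with trivial stabilizer, and uniform distributions on the others. This gives $z_J\in\Delta^J$ of defect at most $2\tau|H_0|$. Contract $\Delta^J$ to $z_J$ by moving linearly on one double coset $H_0sJ$ at a time. During this contraction the defect of a point exceeds its initial value by at most $3\tau|H_0|$.

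Since $\tau<1$, the group $H$ has no nontrivial linear character, so it is perfect. Let $Y$ be as in Lemma~\ref{L-Oliver}. We build an equivariant map $Y\to\Delta$ by induction over skeleta, working on one cell from each orbit. A vertex with stabilizer $J$ is sent to $z_J$. The boundary of a higher cell with stabilizer $J$ has been mapped into $\Delta^J$, and we extend over the cell using the contraction. On the $j$-skeleton the defect is at most $3\tau|H_0|(j+1)$, so on $Y$ it is at most $\eta$.

Subtracting from $(f(sx))_{s\in H}$ its mean and normalizing, we map $X'$ equivariantly to the unit sphere of a representation without nonzero fixed vectors. This sphere is a finite $H$-CW complex with proper stabilizers. It maps equivariantly to $Y$, because the sets $Y^J$ are contractible. Let $\Lambda:X'\to\Delta$ be the composite of the three maps, and put $\lambda(x)=\Lambda(x)(e_H)$. Then $\lambda(sx)=\Lambda(x)(s)$, which proves the lemma.
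\end{proof}

\begin{lemma}\label{L-approximate}
Let $G$ and $X$ be as in Theorem~\ref{T-simple}, with $D=\mdim(X)<+\infty$. For every continuous $f:X\to\Rb^n$ and $\delta>0$ there are a continuous $g:X\to\Rb^n$ within $\delta$ of $f$ and a finite subgroup $H$ of $G$ such that $\{(g(sx))_{s\in H}:x\in X\}$ lies in a finite union of linear subspaces of dimension at most $(D+2\delta)|H|$.
\end{lemma}
\begin{proof}
Take a finite open cover $\cU$ with $\diam f(U)<\delta$ for all $U\in\cU$. The $H_i$ form a F{\o}lner sequence, so there are a finite subgroup $H_0$ and a finite open refinement $\cV$ of $\cU^{H_0}$, with nonempty members, covering no point more than $(D+\delta)|H_0|$ times. Choose points $x_V\in V$ and a partition of unity $\{\zeta_V\}$ subordinate to $\cV$, and put
$$\Psi(x)=\sum_{V\in\cV}\zeta_V(x)\,(f(hx_V))_{h\in H_0}.$$
Then $\Psi(x)_h$ is within $\delta$ of $f(hx)$, and $\Psi(X)$ lies in a finite union of linear subspaces of dimension at most $(D+\delta)|H_0|$.

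Take $H=H_i\supseteq H_0$ so large that $\tau(H)<1$ and $n\eta+n/|H|\le\delta$, with $\eta$ as in Lemma~\ref{L-selector}. Apply that lemma to $X'=\{x:\diam f(Hx)\ge\delta/2\}$, which may be empty, and define
$$g'(x)=\sum_{h\in H_0}\lambda(h^{-1}x)\,\Psi(h^{-1}x)_h\qquad(x\in X').$$
This is a convex combination of points within $\delta$ of $f(x)$. If $s\in H$ and $\lambda(sx)=1$, then $g'(hsx)=\Psi(sx)_h$ for all $h\in H_0$. So the vectors $(g'(sx))_{s\in H}$, $x\in X'$, lie in a finite union of linear subspaces of dimension at most $(D+\delta+n\eta)|H|$.

Let $\bar f(x)=|H|^{-1}\sum_{s\in H}f(sx)$. Take a continuous $H$-invariant $c:X\to[0,1]$ which is $1$ where $\diam f(Hx)\le\delta/2$ and $0$ where $\diam f(Hx)\ge\delta$. Put $g=c\bar f+(1-c)g'$, the second term being $0$ off $X'$. Then $g$ is continuous and within $\delta$ of $f$. As $c$ and $\bar f$ are constant on $H$-orbits, passing from $g'$ to $g$ raises the dimension of the subspaces by at most $n$.
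\end{proof}

\begin{proof}[Proof of Theorem~\ref{T-simple}]
Put $D=\mdim(X)$. By \eqref{E-amenable} and the comparison theorem we need only find $\rho$ with $\mdim_\rM(X,\rho)\le D$, and we may assume $D<+\infty$. For $f$ in the Banach space $C(X,\ell^2)$ define a pseudometric $\rho^f(x,y)=\|f(x)-f(y)\|$. For $j\in\Nb$, let $\cG_j$ be the set of $f$ for which there are $0<\varepsilon<1/j$, a finite subgroup $H$, and a finite open cover $\cU$ of $(\rho^f)_H$-mesh less than $\varepsilon$, such that
$$\log|\cU|<(D+1/j)|H||\log\varepsilon|.$$
This set is open. It is dense by Lemma~\ref{L-approximate}: maps with finite-dimensional range are dense, and a bounded subset of a finite union of subspaces of dimension at most $r$ is covered by $O(\varepsilon^{-r})$ open sets of diameter less than $\varepsilon$. The injective maps also form a dense $G_\delta$ subset of $C(X,\ell^2)$. So there is an injective $f\in\bigcap_j\cG_j$, and $\rho=\rho^f$ is a compatible metric.

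Given $j$, let $\varepsilon$, $H$ and $\cU$ be as above. For large $i$ the group $H_i$ is a disjoint union of cosets $Hs$, and the join of the corresponding covers $s^{-1}\cU$ has $\rho_{H_i}$-mesh less than $\varepsilon$. Hence
$$S(X,\varepsilon,\rho)\le\frac{\log|\cU|}{|H|}<(D+1/j)|\log\varepsilon|.$$
Letting $j\to\infty$ gives $\mdim_\rM(X,\rho)\le D$.
\end{proof}

Corollary~\ref{C-amenable} and Theorem~\ref{T-simple} do not classify the groups of either kind, and neither method applies to nonabelian free groups.

\begin{question}
Which infinite sofic groups satisfy $\mdim_\Sigma(X)=\mdim_{\Sigma,\rM}(X)$ for all actions and all $\Sigma$? Can such a group be nonamenable, or have an element of infinite order?
\end{question}

\end{document}
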